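\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\DD}{\mathcal D}
\newcommand{\pp}{\mathcal P}
\newcommand{\EE}{\mathsf E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\title{Derived invariants computing the cohomology of $BG$ at odd primes}
\author{Claude}
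\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borel's description of $H^*(BG;\F_p)$ by Weyl group invariants breaks down at torsion primes. We show that it holds again, for every simply connected compact Lie group and every odd prime, once the invariants are derived: up to a filtration, $H^*(BG;\F_p)$ is the Ext algebra of $H^*(BT;\F_p)$ over the ring of divided difference operators. For $E_8$ we identify this algebra, over the integers, with the cohomology of the group of coordinate changes of Weierstrass equations of del Pezzo surfaces of degree one. As a consequence, the de Rham cohomology of the stack $BG$ in odd characteristic has the same dimensions as singular cohomology. This answers a question of Totaro for these groups.
\end{abstract}

\maketitle

\section{Introduction}

For a compact connected Lie group $G$ with maximal torus $T$ and Weyl group $W$, a theorem of Borel \cite{Borel} identifies $H^*(BG;\F_p)$ with $H^*(BT;\F_p)^W$ at every odd prime at which $G$ has no torsion. Among simply connected simple groups five cases escape it: $F_4$, $E_6$, $E_7$, $E_8$ at $p=3$, and $E_8$ at $p=5$. These have been studied one at a time, by Toda \cite{Toda} for $F_4$ and through the Rothenberg--Steenrod spectral sequence for the others (see Mimura and Sambe \cite{MS}). For $E_8$ at $3$ that spectral sequence does not collapse, as Kameko and Mimura showed \cite{KM}.

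Adams proposed to recover a uniform picture by restricting to all elementary abelian $p$--subgroups, and conjectured that they detect the cohomology. Broto \cite{Broto} proved this for $F_4$, presenting the ring as a pull-back of rings of modular invariants. Kameko and Yagita \cite{KY} proved it for $E_6$ and $E_7$ at $3$ and for $E_8$ at $5$. Fan \cite{Fan} has since shown that it fails for $PU(p^2)$.

Here we keep the maximal torus and derive the invariants. Let $S=H^*(BT;\F_p)$, and let $\DD$ be the nil-Hecke ring, generated by $S$ and the divided difference operators. Descent along $BT\to BG$ gives a spectral sequence from $\Ext^*_\DD(S,S)$ to $H^*(BG;\F_p)$. Our main result, Theorem~\ref{main}, is that it collapses whenever $G$ is simply connected and $p$ is odd. Thus
$$\gr H^*(BG;\F_p)\cong\Ext^*_\DD(S,S)$$
as algebras, and the right side depends in an explicit way on the root system alone. Its degree zero part is $S^W$.

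The same Ext algebra is the Hodge cohomology of the stack $BG$ in characteristic $p$. Totaro \cite{Totaro} asked how the de Rham cohomology of this stack is related to singular cohomology at torsion primes. It is never smaller, by Kubrak and Prikhodko \cite{KP}, and it is larger for $\mathrm{Spin}(11)$ at $2$. The computations at torsion primes that we know of \cite{Totaro,Primozic,KS} concern $p=2$. We obtain equality of dimensions for all simply connected groups at all odd primes (Corollary~\ref{dR}).

In section two we set up the spectral sequence and the reductions that leave only $E_8$ at $3$ to be treated. In section three we compute its $E_2$--term for $E_8$, over $\Z$, in terms of Weierstrass equations. Section four contains the proof of the collapse.

Descent by divided differences, with the torsion primes inverted, goes back to Demazure \cite{Dem1}; see also Holm and Sjamaar \cite{HS}. The filtration is modelled on the even filtration of Hahn, Raksit and Wilson \cite{HRW}. The use of translations of polynomials in Example~\ref{ex} comes from Toda's work on $BPU(n)$ \cite{Toda2}. The link between $E_8$ and del Pezzo surfaces is classical \cite{Dem2,FM}. The closest precursor of section three is Shepherd-Barron's description of $H^*(G/T;\Z)$ by deformations of rational double points \cite{SB}, and the form of the answer imitates the Weierstrass Hopf algebroid of topological modular forms.

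\section{Derived invariants in $H^*(BT)$}

Let $G$ be compact and connected, and take coefficients in $k=\Z$ or $\F_p$. Call a fibration $X\to BG$ a \emph{cover} if $X$ and the fibre have nonzero free cohomology of finite type, concentrated in even degrees. The $(s+1)$--fold fibre products $X_s$ then have even cohomology, by Leray--Hirsch. They form a simplicial space with realization $BG$, which gives a multiplicative spectral sequence
\begin{equation}\label{ss}
E_2^{s,2w}=\HH^{s,w}(G)=H^s\bigl(H^{2w}(X_\bullet)\bigr)\Longrightarrow H^{s+2w}(BG).
\end{equation}
We call $w$ the \emph{weight}. If $X'$ is another cover, $H^*(X_\bullet\times_{BG}X'_j)$ is the Amitsur complex of a free extension of $H^*(X'_j)$, so it is acyclic. Comparing both covers with $X\times_{BG}X'$ shows that \eqref{ss} does not depend on the cover.

Take $X=BT$ and $S=H^*(BT)$. Then $\Gamma=H^*(X_1)=H^*_T(G/T)$ is finite and free over $S$, and its dual is the nil-Hecke ring $\DD$ \cite[Chapter XI]{Kumar}. Hence $\HH(G)=\Ext_\DD(S,S)$. Let $\Delta$ be the product of the positive roots. If $k=\Z$ or $p$ is odd, restriction to fixed points embeds $\Gamma$ in $\Fun(W,S)$, and the embedding is an isomorphism after inverting $\Delta$. In particular $\HH^0(G)=S^W$.

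For the rest of this section $k=\F_p$ with $p$ odd. We say that $G$ \emph{collapses} if \eqref{ss} collapses at $E_2$. This holds if $BG$ has no $p$--torsion, since then the identity is a cover. Write $F^s$ for the filtration on $H^*(BG)$. No differential hits $\HH^s$ for $s\le2$, so for these $s$ a class $b\in F^s$ has a \emph{symbol} $\sigma(b)\in\HH^s$, which is a permanent cycle. Reduced powers act on $\HH^s$, compatibly with symbols. Steenrod operations preserve $F^s$, and $F^s/F^{s+1}$ lives in degrees congruent to $s$ modulo $2$.

\begin{prop}\label{hodge}
Let $\mathbf G$ be the split reductive group over $\F_p$ corresponding to $G$. Then $\HH^{s,w}(G)\cong H^{s+w}(B\mathbf G,\Omega^w)\cong H^s(\mathbf G,\Sym^w\mathfrak g^*)$.
\end{prop}

\begin{proof}
The second isomorphism is \cite[Corollary 2.2]{Totaro}. For the first, let $\mathbf B$ be a Borel subgroup. The \v Cech nerve of $B\mathbf B\to B\mathbf G$ has terms $\mathbf B\backslash(\mathbf G/\mathbf B)^s$. The Hodge cohomology of $B\mathbf B$ is $S$, and that of $\mathbf G/\mathbf B$ is its mod $p$ Chow ring, both in bidegrees $(w,w)$ \cite{Totaro}. So the Hodge cohomology of the terms lies in these bidegrees, and consists of the tensor powers of a free $S$--module $\Gamma_H$.

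Integration over Bott--Samelson varieties gives a basis of the dual of $\Gamma_H$, as it does for $\Gamma$. These varieties are towers of projective lines. In both theories the integrals are therefore the same iterated divided differences of restrictions to fixed points. Hence $\Gamma_H=\Gamma$ inside $\Fun(W,S)$, and the two cosimplicial rings agree inside $\Fun(W^\bullet,S)$.
\end{proof}

Collapse can be passed between groups in three ways.

\begin{prop}\label{reduce}
\begin{enumerate}[(1)]
\item Let $T\subset H\subset G$, with $H$ connected and $|W|/|W_H|$ prime to $p$. If $H$ collapses, so does $G$.
\item Let $G$ be simply connected, and let $L$ be the centralizer of a cocharacter $\gamma$ on which every root is either zero or prime to $p$. If $G$ collapses, so does $L$.
\item Let $H$ be the kernel of a character of a connected group $L$, with first Chern class $c\ne0$ in $S$. Assume that $H$ is connected and that $c=\int_{L/T}f$ for some $f\in S$. If $L$ collapses, so does $H$.
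\end{enumerate}
\end{prop}

\begin{proof}
(1) Compute $\HH(H)$ from the pull-back of the cover $BT\to BG$. Integration over $G/H$ against the Euler class commutes with the face maps. It shows that $\HH(G)\to\HH(H)$ is injective.

(2) Put $R=S^W$ and $R'=S^{W_L}$, and let $\fp\subset R'$ be the ideal of the line through $\gamma$ modulo $p$. The centralizer of $\gamma(e^{2\pi i/p})$ is connected \cite{Borel}, so it equals $L$. Thus $W_L$ is the stabilizer of $\gamma$ modulo $p$, and $R\to R'$ is \'etale at $\fp$.

Compute $\HH(L)$ from the pulled back cover. Its zeroth term $H^*_T(G/L)$ is free over $S$. The map $S\otimes_RR'\to H^*_T(G/L)$ is finite, and is generically an isomorphism by the localization theorem. Its source is regular after localizing at the homogeneous elements outside $\fp$, so there it is an isomorphism. The other terms are obtained by base change, and hence $\HH(L)_\fp=\HH(G)\otimes_RR'_\fp$. The first nonzero differential for $L$ would be a derivation that kills the image of $\HH(G)$. By \'etaleness it would also kill $R'_\fp$, and so all of $\HH(L)_\fp$.

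It remains to see that $\HH(L)$ embeds in $\HH(L)_\fp$. Multiplication by the central circle $\gamma$ induces an injective ring map $\HH(L)\to\HH(L)[t]$. It sends a homogeneous $g\in R'$ outside $\fp$ to a polynomial with leading coefficient $g(\gamma)\neq0$. So $g$ is not a zero divisor.

(3) The cosimplicial ring of $H$ is that of $L$ modulo the regular element $c$. So $\HH(H)$ is an extension of the kernel and cokernel of $c$ on $\HH(L)$. The Gysin sequence describes $H^*(BH)$ in the same way, with the same shift in total degree. Now $c$ is injective on $\HH^0(L)$ and on $H^*(BL)/F^1$, both being subrings of $S$. It kills $F^1$ by the projection formula. It kills $\HH^{>0}(L)$ because integration against $f$ along the first factor is a homotopy from $c$ to zero. Hence $\HH(H)$ and $H^*(BH)$ have the same dimension in each total degree.
\end{proof}

In (3) it is enough for $c$ to be an integral over $L/L'$, where $L'\supset T$ is connected and without $p$--torsion, because then $\int_{L'/T}$ takes the value $1$.

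We need the cohomology of the Frobenius kernel $\alpha_p\subset\Ga$; see \cite[I.4]{Jantzen}. Its modules are the $k[D]/(D^p)$--modules, and $H^*(\alpha_p,k)=\Lambda(\lambda)\otimes k[\pi]$, with $\lambda$ and $\pi$ in degrees $1$ and $2$. Write $\widehat H(M)=H^*(\alpha_p,M)[\pi^{-1}]$ for Tate cohomology, and $J_n$ for the cyclic module of dimension $n$, with generator $b$.

\begin{lem}\label{tate}
Let $M$ be a commutative $\alpha_p$--algebra, and let $\theta$ generate $H^1(\alpha_p,J_{p-1})$. Then
$$\widehat H(M\otimes\Sym J_p)=\widehat H(M)[b^p],\qquad
\widehat H(M\otimes\Sym J_{p-1})=\widehat H(M)[b^p]\otimes\Lambda(\theta).$$
\end{lem}

\begin{proof}
For $0<i<p$ the module $\Lambda^iJ_p$ is a summand of a tensor power, so it is free, and $\Lambda^pJ_p=k$. The square of the Heller shift $\Omega$ is the identity. Hence the Koszul complex shows that $\Sym^nJ_p$ is stably $k$ if $p\mid n$, and is free otherwise. For $p\mid n$ the invariant $b^n$ is not in the image of $D$, so it spans the trivial summand. The exact sequences $0\to\Sym^{n-1}J_p\to\Sym^nJ_p\to\Sym^nJ_{p-1}\to0$ now show that $\Sym J_{p-1}$ is stably $k[b^p]\otimes(k\oplus J_{p-1})$. Finally, $\theta$ is a stable isomorphism $\Omega k\to J_{p-1}$.
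\end{proof}

\begin{example}\label{ex}
Let $m$ be prime to $p$. We show that
$$H=\bigl(SU(p)\times SU(p)\bigr)/\{(\zeta,\zeta^m):\zeta^p=1\}$$
collapses. It is the kernel of the character $\det_1^m\det_2^{-1}$ of the group $L=(U(p)\times U(p))/\{(z,z^m)\}$.

The fibration $B(U(p)\times U(p))\to BL$ is a cover with fibre $BS^1$. It identifies $\HH(L)$ with the cohomology of $\Ga$ acting by translation on pairs $f_1,f_2$ of monic polynomials of degree $p$. These are the two Chern polynomials, the second with its roots divided by $m$. Write $f_1=X^p+c_1X^{p-1}+\dots+c_p$. Use the coefficients of $f_1$ and $d=f_2-f_1$ as coordinates, and filter by powers of the ideal generated by all of them except $c_p$. In the associated graded ring, $c_p$ is translated by $r^p$. By Shapiro's lemma the resulting spectral sequence starts from $H^*(\alpha_p,\Sym J_{p-1}\otimes\Sym J_p)$.

The cone of $\pi$ therefore has cohomology only in degrees $\le1$, so $\HH^{>0}(L)$ embeds in $\HH(L)[\pi^{-1}]$. By Lemma~\ref{tate} the localized first term is
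$$\Lambda(\lambda,\theta)\otimes k[\pi^{\pm1},\,c_{p-1}^p,\,d(0)^p].$$
The generators $\lambda$, $\theta$, $\pi$ represent classes of $H^*(\Ga,k)$, the first two being those of the cocycles $r$ and $r^p$. These are permanent cycles in \eqref{ss}: they come from the corresponding spectral sequence for the path fibration over $K(\Z,3)$, which collapses by Cartan's computation of $H^*(K(\Z,3))$. The last two generators represent the discriminant of $f_1$ and the resultant of $f_1,f_2$. Up to units these are symbols of Chern classes of $V_1^*\otimes V_1$ and $\psi^m(V_1^*)\otimes V_2$, where $V_1$, $V_2$ are the standard representations. So $\HH(L)[\pi^{-1}]$ is generated by permanent cycles, and $L$ collapses.

If $t$, $t'$ are the tautological classes on $\mathbb P^{p-1}\times\mathbb P^{p-1}$, the integral of $(mt-t')^{2p-1}$ is $\binom{2p-1}{p}\equiv1$ times the Chern class of our character, up to sign. Proposition~\ref{reduce}(3) now applies.
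\end{example}

\section{Weierstrass equations for $BE_8$}

Give $t,x,y$ the weights $6,10,15$. Let $Y=\Spec\mathcal A$ be the affine space over $\Z$ of equations
$$F=y^2-x^3-t^5+(\text{monomials of weight}<30).$$
Grade its fifteen coordinates so that $F$ has weight $30$. The unipotent group $\UU$ of substitutions
$$t\mapsto t+\tau,\qquad x\mapsto x+rt+e,\qquad y\mapsto y+u_0+u_1t+u_2t^2+u_3x$$
acts on $Y$, and is graded in the same way. Its coordinates have weights $3,4,5,6,9,10,15$. Those of $Y$ have these weights together with $2,8,12,14,18,20,24,30$, whose product is the order of $W=W(E_8)$.

\begin{thm}\label{model}
For $k=\Z$ or $\F_p$, with $p$ any prime, there is an isomorphism of bigraded algebras $\HH(E_8)\cong H^*(\UU,\mathcal A\otimes k)$.
\end{thm}

\begin{proof}
Work over $\Z$. We construct a map $v\mapsto F_v$ from $\ft=\Spec S$ to $Y$, and show that the action groupoid of $\UU$ restricts along it to $\Spec\Gamma$.

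Let $C$ be the cuspidal cubic, whose smooth locus and $\Pic^0$ are $\Ga$. Regard the $E_8$ lattice as $K^\perp$ in $\Z^{1,8}=\langle\epsilon_0,\dots,\epsilon_8\rangle$, where $K=-3\epsilon_0+\epsilon_1+\dots+\epsilon_8$. A point $v$ of $\ft=\operatorname{Hom}(K^\perp,\Ga)$ extends to $\Z^{1,8}\to\Pic C$ by $-K\mapsto[0]$. Embed $C$ in the plane by $v(\epsilon_0)$, and blow up the points $v(\epsilon_i)$ successively on its strict transforms. This gives a surface $X_v$ with anticanonical curve $C$, and a marking of its Picard group for which restriction to $C$ is $v$. We use the following standard facts \cite{Dem2,FM}. The surface $X_v$ is the minimal resolution of its anticanonical model, and equals it if $\Delta(v)\ne0$. In that case each $w\in W$ carries the marking to another one, and so gives an isomorphism $X_v\cong X_{wv}$ that is the identity on $C$.

The surfaces form a family over $\ft$, equivariant for scaling. Induction along $C$ gives $H^1(X_v,-nK)=0$ for $n\geq0$, so the anticanonical ring is free over $S$ and commutes with base change. At $v=0$, with $C$ given by $\eta^2\zeta=\xi^3$, the ring is generated by
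$$z=\eta^2\zeta-\xi^3,\qquad t=\zeta^3,\qquad x=\xi\zeta^5,\qquad y=\eta\zeta^8,$$
with the relation $y^2=x^3+t^5z$. If $z$ has weight $0$, the other generators have weights $6,10,15$. Lift the generators and the relation homogeneously over $S$, and set $z=1$. This defines the graded map $v\mapsto F_v$.

Suppose $F_v$ lies in the orbit of $F_0$, over an algebraically closed field. Then $\mathbb G_m$ acts on $X_v$, nontrivially on $\Pic^0C$ and trivially on $\Pic X_v$. This forces $v=0$. A comparison of coefficients shows that, in every characteristic, only the identity point of $\UU$ fixes $F_0$. So $\UU\times\ft\to Y$ is a graded map of affine $15$--spaces with finite fibres over the origin. It is therefore finite and flat, of degree $|W|$ by the weights. Consequently the restricted groupoid $\{(v,v',g):gF_v=F_{v'}\}$ is $\Spec\Gamma'$, with $\Gamma'$ free of rank $|W|$ over $S$. By faithfully flat descent its cohomology with coefficients in $k$ is $H^*(\UU,\mathcal A\otimes k)$.

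Where $\Delta$ is invertible, consider the isomorphism $X_v\cong X_{wv}$. After rescaling, it fixes $t,x,y$ modulo $z$, since it is the identity on $C$. It then fixes $z$, by the coefficient of $t^5z$. So it is given by an element of $\UU$. This element determines $w$ at every point, through its action on Picard groups. We obtain $|W|$ disjoint sections, so that
$$\Gamma'[\Delta^{-1}]=\Fun(W,S[\Delta^{-1}])=\Gamma[\Delta^{-1}],$$
compatibly with the groupoid structures. Over $\mathbb Q$ the stabilizers in $\UU$ are finite and unipotent, hence trivial. So $\Spec\Gamma'_{\mathbb Q}\to\ft\times\ft$ is a finite monomorphism, and $\Gamma'_{\mathbb Q}$ is the image of $S_{\mathbb Q}\otimes S_{\mathbb Q}$. By Borel's theorem the same holds for $\Gamma_{\mathbb Q}$. Roots are primitive, so no height one prime of $S$ contains both $\Delta$ and a prime number. The free modules $\Gamma$ and $\Gamma'$ thus agree at all height one primes, and are equal.
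\end{proof}

Over $\F_3$ we can complete the square and remove the term $t^4$ by translating $t$. The equations become $y^2=f$, with
\begin{multline*}
f=x^3+t^5+axt^3+e_4x^2t+e_{10}x^2+a_8xt^2+a_{14}xt+a_{20}x\\+b_{12}t^3+b_{18}t^2+b_{24}t+b_{30}.
\end{multline*}
Subscripts are weights, and $a$ has weight $2$. The substitutions preserving this form are
\begin{equation}\label{action}
t\mapsto t+ar,\qquad x\mapsto x+rt+q-ar^2.
\end{equation}
They define an action of $U=\Ga^2$, with coordinates $r,q$ of weights $4,10$, on the polynomial ring $A$ in the ten coefficients. Hence $\HH(E_8)=H^*(U,A)$ at $p=3$. The functions $a$, $e_4$ and $e'=e_{10}+aa_8$ are invariant, and
\begin{equation}\label{formulas}
\begin{aligned}
a_8&\mapsto a_8-e_4r,\qquad\qquad a_{14}\mapsto a_{14}-e_4q-e'r,\\
b_{12}&\mapsto b_{12}+r^3+e_4r^2+a_8r+aq,\\
b_{18}&\mapsto b_{18}+a_{14}r+a_8q+e'r^2-e_4rq+(a^3-ae_4)r^3.
\end{aligned}
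\end{equation}

\section{On the cohomology of $BG$ at odd primes}

\begin{thm}\label{main}
Let $G$ be a simply connected compact Lie group and $p$ an odd prime. Then \eqref{ss} collapses at $E_2$, so that $\gr H^*(BG;\F_p)\cong\Ext^*_\DD(S,S)$ as bigraded algebras.
\end{thm}

\begin{cor}\label{dR}
For such $G$ and $p$, and for every $n$,
$$\dim H^n_{\mathrm{dR}}(B\mathbf G/\F_p)=\sum_w\dim H^{n-2w}(\mathbf G,\Sym^w\mathfrak g^*)=\dim H^n(BG;\F_p).$$
\end{cor}

\begin{proof}
The second equality follows from Theorem~\ref{main} and Proposition~\ref{hodge}. The first term is at most the second by the Hodge spectral sequence. It is at least the third by the inequality of Kubrak and Prikhodko \cite{KP}.
\end{proof}

Until the proof of Theorem~\ref{main}, let $G=E_8$, $k=\F_3$ and $\HH=H^*(U,A)$. Let $\lambda,\lambda'\in\HH^1$ be the classes of $r$ and $q$. Let $\pi,\pi'\in\HH^2$ be those of $r^2\otimes r+r\otimes r^2$ and $q^2\otimes q+q\otimes q^2$. We will show that $\MM=\HH[\pi^{-1}]$ is generated by permanent cycles, and that $\HH^s$ embeds in $\MM$ for $s\ge5$.

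\subsection*{An algebraic spectral sequence}
Filter the cobar complex decreasingly, by giving the variables the following degrees $\nu$. Put $\nu(r)=\nu(b_{12})=0$ and $\nu(q)=\nu(a)=3$. For the other coefficients, give the coefficient of $x^it^j$ the degree $9-2(i+j)$. Under \eqref{action},
\begin{gather*}
x^3\mapsto x^3+r^3t^3+q^3-a^3r^6,\qquad t^3\mapsto t^3+a^3r^3,\\
ax+t^2\mapsto ax+t^2+aq.
\end{gather*}
It follows that the action is filtered. In the associated graded action $b_{12}$ is translated by $r^3$, and $b_{30}+a^3b_{12}^2$ by $q^3$. The spaces $\langle a_8,e_4\rangle$, $\langle b_{18},a_{14},e_{10}\rangle$ and $\langle b_{24},a_{20}\rangle$ are acted on linearly through $r$, and restrict to $\alpha_3$ as $J_2$, $J_3$ and $J_2$. By Shapiro's lemma we obtain a multiplicative spectral sequence
\begin{equation}\label{alg}
H^*\bigl(\alpha_3\times\alpha_3,\;k[a]\otimes\Sym(J_2\oplus J_3\oplus J_2)\bigr)\Longrightarrow\HH .
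\end{equation}

Define the \emph{level} of an element of bidegree $(s,w)$ to be $\ell=w-6s$. Its total degree is then $13s+2\ell$, and $\pi$ has level $0$. The left side of \eqref{alg} is a subquotient of a polynomial ring tensored with $\Lambda(\lambda,\lambda')\otimes k[\pi,\pi']$. So it vanishes in levels below $-2$, $\nu$ is bounded in each level, and $\HH^{2,12}$ is spanned by $\pi$.

Inverting $\pi$ gives a spectral sequence $\EE_\rho$ converging to $\MM$. Its differentials raise $s$ by $1$ and lower the level by $6$. By Lemma~\ref{tate},
$$\EE_1=\Lambda(\lambda,\lambda',\theta_1,\theta_2)\otimes k[\pi^{\pm1},\pi',a,\delta,N,B],$$
where $\delta=a_8^3$, $N=b_{18}^3$, $B=b_{24}^3$, and $\theta_1,\theta_2$ come from the two copies of $J_2$. The degrees are
$$\begin{array}{c|ccccccccc}
&\lambda&a&\lambda'&\theta_1&\pi'&\theta_2&\delta&N&B\\\hline
s&1&0&1&1&2&1&0&0&0\\
\ell&-2&2&4&6&18&22&24&54&72\\
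\nu&0&3&3&3&9&7&9&15&21
\end{array}$$
We call the first seven generators \emph{low}. The class in $\EE_\infty$ of an element of $\MM$ is its \emph{leading form}. The table gives the following.
\begin{itemize}
\item[$(*)$] Each of $\lambda$, $\lambda'$, $\theta_1$, $\pi'$, $\theta_2$, $\delta$, $B$, $\theta_2N$ has strictly smaller $\nu$ than every other monomial of the same bidegree.
\end{itemize}
For the last two, note that a monomial in the low generators with $\nu\le22$ has level at most $62$.

\begin{lem}\label{torsion}
Each of $a$, $\lambda\theta_1/\pi$, $\delta$, $N^3$, $B^3$ is represented by an element of $\HH^0$. Some nonzero element of $k[\pi^{\pm1},\pi',a,\delta,N^3,B^3]$ vanishes in $\EE_\infty$.
\end{lem}

\begin{proof}
The group $\widehat H^0(J_2)$ is spanned both by $e_4$ and by $\lambda\theta_1/\pi$. By \eqref{formulas}, the element
$$\delta_0=a_8^3+e_4^3b_{12}-e_4^2a_8^2+ae_4(e_4a_{14}-e'a_8)$$
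is invariant, and it represents $\delta$. The scheme of pairs $(g,f)$ with $b_{12}(gf)=b_{30}(gf)=0$ is free over $A$, with filtered basis $r^iq^j$ for $i,j<3$. The norms $n_{18}$, $n_{24}$ of the functions $b_{18}(gf)$, $b_{24}(gf)$ are invariant. They represent $N^3$ and $B^3$.

For the second assertion put $\kappa=a(\delta_0-a^{12})$ and $\bar A=A[\kappa^{-1}]/(e_4,e')$. Where $e_4\neq0$, the functions $a_8,a_{14}$ give an equivariant map to $U$, so higher cohomology vanishes. The same holds where $e_4=0$ and $ae'\ne0$, using $a_{14},b_{12}$. Hence the kernel of $\MM[\kappa^{-1}]\to H^*(U,\bar A)[\pi^{-1}]$ consists of nilpotent elements.

In $\bar A$ we have $\kappa=a(a_8-a^4)^3$, and $R=k[a,a_8,a_{14},\kappa^{-1}]$ consists of invariants. By \eqref{formulas}, $U$ translates $(b_{12},b_{18})$ through an isogeny. Its kernel $U_0$ has order $3$, and is given by $q=\varepsilon r$, $r^3=\varepsilon'r$ with $\varepsilon,\varepsilon'\in R$. Thus
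$$H^*(U,\bar A)=H^*(U_0,R[a_{20},b_{24},b_{30}]),\qquad \pi'=\varepsilon^3\pi .$$
A polynomial $a_{20}x+b_{24}t+b_{30}$ fixed by $U_0$ is constant. So the fixed locus of $U_0$ has dimension at most $1$ over $R$, and at most $4$ in all. The five invariants $a,\delta_0,n_{18},n_{24},\varepsilon^3$ therefore satisfy a nontrivial polynomial relation $\Phi$ on it. Off this locus $U_0$ acts freely, so a power of any invariant vanishing on it kills $\pi$. Hence a power of $\kappa\,\Phi(a,\delta_0,n_{18},n_{24},\pi'/\pi)$ is zero in $\MM$. Take the part of lowest $\nu$ in one of its homogeneous components.
\end{proof}

\subsection*{Classes in $H^*(BE_8)$}
Let $x_4$ be the reduction of a generator of $H^4(BG;\Z)$; the generator restricts to the quadratic form of the $E_8$ lattice. Using the Milnor operations, define
$$\begin{array}{c|cccc|cc}
\text{class}&x_9&x_{21}&x_{25}&x_{57}&x_{165}&x_{324}\\\hline
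&Q_1x_4&Q_2x_4&\pp^1x_{21}&Q_3x_4&Q_4x_4&c_{162}(\mathrm{ad})\\
s,\ \ell&1,\,-2&1,\,4&1,\,6&1,\,22&1,\,76&0,\,162
\end{array}$$
$$\begin{array}{c|ccc|c}
\text{class}&x_{26}&x_{62}&x_{74}&x_{170}\\\hline
&Q_2x_9&\pp^9x_{26}&Q_3x_{21}&Q_4x_9\\
s,\ \ell&2,\,0&2,\,18&2,\,24&2,\,72
\end{array}$$
By parity each class lies in $F^s$ for the indicated $s$, so it has a symbol of the indicated level. The symbol of $x_4$ has level $2$. Let $\BB$ be the free graded commutative algebra
$$\BB=\Lambda(x_9,x_{21},x_{25},x_{57})\otimes k[x_{26}^{\pm1},x_4,x_{62},x_{74}],$$
filtered increasingly by level. We may replace $x_4$, $x_{57}$, $x_{74}$ by the generators
\begin{gather*}
\tilde x=x_4-\frac{x_9x_{21}}{x_{26}},\qquad
\tilde\theta=x_{57}-\frac{x_{62}x_{21}-x_{74}x_9}{x_{26}},\\
\mu=\frac{x_{74}-\tilde x^3x_{62}}{x_{26}}+\tilde x^{12},
\end{gather*}
of levels $2$, $22$, $24$. Put $h=\tilde x\mu-x_{26}^2$, of degree $52$ and level $26$.

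\begin{lem}\label{detect}
There is an elementary abelian subgroup $E\subset G$, on which $x_{26}$ is a nonzero polynomial, with these properties.
\begin{enumerate}[(1)]
\item The kernel of $\BB\to H^*(BE)[x_{26}^{-1}]$ is $(h^2,h\tilde\theta)$.
\item None of $x_{170}$, $x_{165}$, $x_{324}$ restricts into the algebra generated by the image of $\BB$ and the classes preceding it in this list.
\end{enumerate}
\end{lem}

\begin{proof}
Take the maximal rank subgroup $H=SU(9)/(\Z/3)$. Its centre $Z$ has order $3$, and is defined by a lattice vector $\gamma$ with $(\gamma,\gamma)=8$. Let $V=\F_3^4\subset H$ be the image of the extraspecial group $3^{1+4}\subset SU(9)$. Its normalizer induces $Sp_4(\F_3)$ on $V$. Put $E=Z\times V$.

Write $H^*(BZ)=\Lambda(v)\otimes k[u]$, and let $\iota$ generate $H^2(BH;\F_3)$. By the integral K\"unneth formula, $x_4$ pulls back to $BZ\times BH$ as $c_1u^2+c_2Q_0(v\iota)+x_4|_{H}$. Restricting to $BZ\times BT$ shows that $c_1=(\gamma,\gamma)/2=1$ and, the lattice being unimodular, that $c_2\ne0$. On $V$ the class $\iota$ is the symplectic form. Also $x_4|_V=0$, since $H^4(BV;\Z)$ has no $Sp_4(\F_3)$--invariants. Thus
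$$x_4|_E=u^2+Q_0\phi,\qquad \phi=v\wedge\langle\ ,\ \rangle,$$
for a symplectic form $\langle\ ,\ \rangle$ on $V$.

Regard $H^*(BE)$ as alternating forms on $E$ with polynomial coefficients. Let $v_0=(u,z_0)$ be the generic vector, and $v_i=(u^{3^i},z_i)$ its Frobenius powers. The vectors $v_0,\dots,v_4$ form a basis over the field of fractions $\mathbb K$, and $Q_i$ is contraction with $v_i$. Hence $Q_ix_4$ restricts to $\phi(v_0,v_i,-)$ for $i\ge1$, and $x_{25}$ to $\phi(v_1,v_2,-)$.

Set $u=1$, $m_i=z_{i+1}-z_i$ and $\xi_i=\langle m_0,m_i\rangle$. Then
\begin{align*}
x_{26}&\mapsto\phi(v_0,v_1,v_2)=\xi_1, & x_{62}&\mapsto\phi(v_0,v_1,v_3)=\xi_1+\xi_2,\\
x_{74}&\mapsto\phi(v_0,v_2,v_3)=\xi_2+\xi_1^3, & x_{170}&\mapsto\phi(v_0,v_1,v_4)=\xi_1+\xi_2+\xi_3.
\end{align*}
The adjoint representation restricts to $H$ as $\mathfrak{sl}_9\oplus\Lambda^3\oplus\overline{\Lambda^3}$. A character computation shows that each character of $E$ nontrivial on $V$ occurs once, and each nontrivial character of $E/V$ four times. Its total Chern class, with $u$ restored, is therefore
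$$(1-u^2)^4\prod_{0\ne\chi\in V^*}\bigl(1-u^2+\chi(z_1-u^2z_0)\bigr).$$
So $x_{324}$ restricts, at $u=1$, to $D_1$ plus a constant. Here $D_1,\dots,D_4$ are the Dickson invariants of $m_0$, which satisfy
$$m_4+D_1m_3+D_2m_2+D_3m_1+D_4m_0=0.$$
Up to sign, $D_4$ is the square of the Pfaffian of $(\langle m_i,m_j\rangle)_{0\le i,j\le3}$, a polynomial in $\xi_1,\xi_2,\xi_3$. Pairing the identity with $m_1$ and $m_2$ shows that $D_2$ and $D_3$ lie in $k(\xi_1,\xi_2,\xi_3,D_1)$. This field thus has transcendence degree $4$. So $u$ and the restrictions of $x_{26},x_{62},x_{170},x_{324}$ are algebraically independent, which proves (2) for $x_{170}$ and $x_{324}$.

The form $Q_0\phi=\phi(v_0,-,-)$ has rank $4$ and kernel $v_0$. The five $1$--forms $x_9,x_{21},x_{25},x_{57},x_{165}$ are therefore independent over $\mathbb K$, which proves (2) for $x_{165}$.

For (1), note that $x_9,x_{21},x_{25}$ restrict to a basis of the dual of the span of $v_0,v_1,v_2$. The class $\tilde\theta$ is a nonzero $1$--form vanishing on this span. Also $\tilde x=u^2+\omega$, where $\omega$ is a nonzero $2$--form with this span as kernel. For a polynomial $g$ over $k[x_{26}^{\pm1},x_{62},x_{74}]$ we get
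$$g(\tilde x)\mapsto g(u^2)+g'(u^2)\,\omega,\qquad g(\tilde x)\tilde\theta\mapsto g(u^2)\tilde\theta .$$
The formulas above show that $h$, as a polynomial in $\tilde x$, vanishes at $u^2$, and that its derivative $\mu$ does not. It is irreducible, so by transcendence degree it generates the ideal of all $g$ with $g(u^2)=0$. This gives (1).
\end{proof}

In particular $x_{26}\ne0$. As $\HH$ vanishes in levels below $-2$, it follows that $\sigma(x_{26})=\pm\pi$. The ring $\mathbf H=H^*(BG)[x_{26}^{-1}]$ inherits an increasing filtration by level, bounded below, and $\gr\mathbf H$ is a subquotient of $\MM$. In a fixed degree, levels differ by multiples of $13$. Subtracting polynomials one level at a time gives the following.
\begin{itemize}
\item[$(\dagger)$] Suppose that the symbols of some classes generate a subalgebra of $\MM$ containing everything of level at most $\ell-13$. If $b\in\mathbf H$ has level $\ell$ and its symbol lies in this subalgebra, then $b$ is a polynomial in those classes.
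\end{itemize}

\begin{prop}\label{generate}
The algebra $\MM$ is generated by $\pi^{-1}$ and the symbols of $x_4$ and the ten classes above. The symbol $\pi_2=\sigma(x_{62})$ has leading form $\pm\pi'$, and $\MM$ is spanned over $k[\pi^{\pm1},\pi_2]$ by the images of the groups $\HH^s$ with $s\le7$.
\end{prop}

\begin{proof}
We identify leading forms up to nonzero scalars.

\emph{Step 1: low levels.}
By Lemma~\ref{detect}, $\BB\to\mathbf H$ is injective in levels below $46$. In levels below $52$, the algebras $\gr\BB$ and $\EE_1$ have the same dimension in each bidegree. But $\gr\mathbf H$ is a subquotient of $\MM$, and $\gr\MM$ is a subquotient of $\EE_1$. So in levels below $46$ no differential of either spectral sequence starts or ends, $\BB\to\mathbf H$ is a filtered isomorphism, and $\gr\BB\cong\MM$.

In particular the low generators are infinite cycles, and the symbols of the generators of $\BB$ other than $x_{26}$ are indecomposable. By $(*)$, the symbols of $x_9,x_{21},x_{25},x_{62},x_{57},\tilde\theta,\mu$ have leading forms $\lambda,\lambda',\theta_1,\pi',\theta_2,\theta_2,\delta$. That of $\tilde x$ has leading form $a+c\lambda\lambda'/\pi$ for some $c\in k$.

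\emph{Step 2: $B$ is an infinite cycle.}
Restrict to the invariant subspace on which all coefficients but $b_{12},b_{24},b_{30}$ vanish. Its cohomology is $k[b_{24}]\otimes H^*(\alpha_3\times\alpha_3)$, and $\sigma(x_{57})$ restricts to $\pm b_{24}\lambda$. Apply the connecting map $H^1\to H^2$ for Witt vectors of length two. We obtain a class in $\HH^{2,84}$ that restricts to $\pm b_{24}^3\pi$. Restriction preserves $\nu$, so by $(*)$ this class has leading form $B\pi$.

\emph{Step 3: the first differential.}
By Lemma~\ref{torsion}, $\EE_\infty\neq\EE_1$. All other generators are infinite cycles, so the first nonzero differential is $d_\rho N\ne0$. This element spans the boundaries with $s=1$ and $\ell=48$, because $N$ is the only monomial of its bidegree that involves $N$.

Hence $\gr\BB\to\MM$ has a nonzero kernel in that bidegree. Lift a nonzero element of this kernel to $\BB$. Its image in $\mathbf H$ has level at most $35$. By Step 1 we may correct it in lower level, and obtain an element of the kernel of $\BB\to\mathbf H$ of degree $109$ and level $48$. By Lemma~\ref{detect}(1) it is a multiple of $h\tilde\theta$ by a scalar. So the product of the symbols of $\tilde x$, $\mu$ and $\tilde\theta$ vanishes in $\MM$, and the product of their leading forms is a boundary. Up to a scalar,
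$$d_\rho N=g\,\theta_2,\qquad g=(a+c\lambda\lambda'/\pi)\,\delta .$$
Put $P=k[\pi^{\pm1},\pi',a,\delta,B,N^3]$ and $P'=P\otimes\Lambda(\lambda,\lambda',\theta_1)$. The element $g$ is regular in $P'$, so
\begin{equation}\label{page}
\EE_{\rho+1}=P'\oplus(P'/g)\,\theta_2\oplus(P'/g)\,\theta_2N\oplus P'\,\theta_2N^2 .
\end{equation}

\emph{Step 4: $x_{170}$ and $x_{165}$.}
By \eqref{page}, the symbols from $\BB$ generate $\MM$ in levels below $70$. By $(\dagger)$ and Lemma~\ref{detect}(2), $\sigma(x_{170})$ is not in the algebra they generate. In its bidegree, $B\pi$ is the only monomial of \eqref{page} that is not a monomial in $\pi^{\pm1}$ and the low generators. By $(*)$ it is therefore the leading form of $\sigma(x_{170})$. The same argument, with $x_{170}$ adjoined, shows that $\theta_2N$ is an infinite cycle, and is the leading form of $\sigma(x_{165})$.

\emph{Step 5: the last summand does not survive.}
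The first three summands of \eqref{page} now consist of infinite cycles. Together they have rank $8$ over $P$, and the last summand is free of rank $8$. Let $Z_\infty$ and $B_\infty$ be the submodules of infinite cycles and eventual boundaries. Since $P$ is noetherian, only finitely many differentials are nonzero, and the ranks of $Z_\infty$ and $B_\infty$ add up to $16$. The ranks are equal, because $\EE_\infty$ is a torsion module by Lemma~\ref{torsion}. So $Z_\infty$ has rank $8$, and it equals the sum of the first three summands.

Thus $\MM$ is generated by the symbols used so far, together with $n_{18}$. By $(\dagger)$ and Lemma~\ref{detect}(2), $\sigma(x_{324})$ is not a polynomial in those symbols. It has the bidegree of $n_{18}$, so it can replace $n_{18}$ as a generator. This proves the first assertion.

\emph{Step 6: spanning.}
Over $k[\pi^{\pm1},\pi',a,\delta,N^3,B^3]$, the module $\EE_\infty$ is spanned by products of three factors, one from each of
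\begin{gather*}
\{1,\ \lambda\theta_1/\pi,\ \lambda,\ \lambda',\ \theta_1,\ \lambda'\lambda\theta_1/\pi,\ \lambda\lambda',\ \lambda'\theta_1\},\\
\{1,\ \theta_2,\ \theta_2N\},\qquad\{1,\ B\pi,\ B^2\pi^2\}.
\end{gather*}
By Lemma~\ref{torsion} and the previous steps, these factors are represented by classes of $\HH^s$ with $s\le2$, $s\le1$ and $s\le4$ respectively. The elements $a,\delta,N^3,B^3$ are represented in $\HH^0$. The last assertion follows by induction on $\nu$.
\end{proof}

\begin{prop}\label{inject}
The map $\HH^s\to\MM$ is injective for $s\ge5$.
\end{prop}

\begin{proof}
Let $b\in\HH^{s,w}$ satisfy $\pi^mb=0$, where we may take $m>w$ to be a power of $3$. We have $\pp^ib=0$ for $i>w$. Applying $\pp^{9m}$ and the Cartan formula gives $(\pp^9\pi)^mb=0$, and $\pp^9\pi=\pm\pi_2$. So the kernel of $\HH\to\MM$ is the local cohomology $H^0_I(\HH)$, where $I=(\pi,\pi_2)$.

Multiply the cobar complex $C$ on the left by a cocycle representing $\pi$, and on the right by one representing $\pi_2$. This makes $C$ a differential graded module over $k[\pi,\pi_2]$. Let $\mathfrak m\subset A$ be the ideal of the orbit of $x^3+t^5$. The stabilizer $\alpha_3\times\alpha_3$ is unipotent, so $A$ has a filtration by invariant ideals, finite in each weight, whose quotients are shifts of $A/\mathfrak m$. Now
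$$H^*(U,A/\mathfrak m)=\Lambda(\lambda,\lambda')\otimes k[\pi,\pi'],$$
and $\pi_2$ acts on it as $\pm\pi'$ by Proposition~\ref{generate}. Hence the Koszul complex of $C$ on $\pi^n,\pi_2^n$ has cohomology in degrees at most $4n-2$. Passing to the colimit, the \v Cech complex of $C$ on $\pi,\pi_2$ has no cohomology in positive degrees. In the spectral sequence from $H^*_I(\HH)$ to this cohomology, the differential
$$d_2\colon H^0_I(\HH)^s\longrightarrow H^2_I(\HH)^{s-1}$$
is therefore injective for $s\geq1$.

By Proposition~\ref{generate}, $H^2_I(\HH)$ is spanned by elements $b\,\pi^{-i}\pi_2^{-j}$, with $i,j\ge1$ and $b\in\HH^s$ for some $s\le7$. These have cohomological degree at most $3$. So $H^0_I(\HH)^s=0$ for $s\ge5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the K\"unneth formula we may assume that $G$ is simple. By Borel \cite{Borel} only the five torsion cases remain.

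For $F_4$ at $3$ and $E_8$ at $5$, the group of Example~\ref{ex} is a subgroup of maximal rank, with $m=1$ and $m=2$ respectively. The indices of the Weyl groups are $32$ and $48384$, so Proposition~\ref{reduce}(1) applies.

For $E_8$ at $3$, all weights in $H^*(U,A)$ are even. A differential $d_r$ lowers the weight by $(r-1)/2$, so it vanishes unless $r\equiv1\pmod4$. The first nonzero differential would be a derivation of $\HH$ with values in degrees $s\ge5$. It would vanish on $\MM$ by Proposition~\ref{generate}, and so on $\HH$ by Proposition~\ref{inject}.

The roots of $E_8$ take the values $0,\pm1,\pm2$ on a coroot. The centralizer of the coroot is $(E_7\times S^1)/(\Z/2)$, which collapses at $3$ by Proposition~\ref{reduce}(2). Hence $E_7$ collapses.

Finally, let $\gamma$ be twice the minuscule coweight of $E_7$. The roots take the values $0,\pm2$ on it, so its centralizer $L=(E_6\times S^1)/(\Z/3)$ collapses. Let $c$ be the Chern class of the character of $L$ with kernel $E_6$. The circle $\gamma$ has weight $3$ on this character, and weight $1$ on a $27$--dimensional representation of $L$. The closed orbit in the projective space of that representation is the Cayley plane, of dimension $16$ and degree $78$. Its stabilizer in $L$ is of type $D_5$ and has no $3$--torsion. The integral of the seventeenth power of the equivariant hyperplane class is a multiple of $c$. Restricting to $\gamma$ shows that the multiple is $\pm17\cdot78/3=\pm442$, which is prime to $3$. So $E_6$ collapses by Proposition~\ref{reduce}(3).
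\end{proof}

For the largest exceptional group, Theorems~\ref{model} and~\ref{main} give
$$\gr H^*(BE_8;\F_3)\cong H^*\bigl(\Ga^2,\;\F_3[a,e_4,e_{10},a_8,a_{14},a_{20},b_{12},b_{18},b_{24},b_{30}]\bigr),$$
with the action \eqref{action}. At $5$, completing the square and the cube leaves $\Ga$ acting by translation of $t$ on the equations $y^2=x^3+f_3(t)x+f_5(t)$, where $\deg f_3\le3$ and $f_5$ is monic of degree $5$. Its cohomology is $\gr H^*(BE_8;\F_5)$. We have not determined the multiplicative extensions. At the prime $2$, Corollary~\ref{dR} fails for $\mathrm{Spin}(11)$ \cite{Totaro}. Theorem~\ref{model} still gives the $E_2$--term of a spectral sequence converging to $H^*(BE_8;\F_2)$, but we have not computed its differentials.

\end{document}
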